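\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\title[Localization for Weierstrass potentials]{Level Spacing, Positive Lyapunov Exponents, and Localization for Weierstrass Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

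\begin{document}

\begin{abstract}
We study one-frequency Schr\"odinger operators sampled from a nowhere differentiable Weierstrass function, possibly perturbed by a more regular function. Wang and You proved that the Weierstrass model has purely absolutely continuous spectrum at small coupling. We establish the insulating phase. For almost every frequency and every large coupling $\lambda$, the Lyapunov exponent is at least $\log\lambda-C$ at all energies. For almost every frequency and every coupling, the exponent is continuous, and Anderson localization holds for almost every phase wherever it is positive. The Weierstrass model therefore has a metal--insulator transition. Moreover, at every nonzero coupling most of its states are localized for a set of frequencies of positive measure, which answers the all-frequency problem of Wang and You in the negative. The results follow from a level spacing estimate in which the digits of the frequency and of the phase take the place of analyticity.
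\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A one-frequency Schr\"odinger operator is expected to conduct at small coupling and to insulate at large coupling. For analytic sampling functions, the insulating half of this picture consists of three theorems: the Lyapunov exponent is positive at all energies \cite{He,SoS}, it is continuous \cite{GS}, and Anderson localization holds where it is positive \cite{BG,GJ}. Outside the analytic class, such results have been obtained from transversality \cite{Kl,WZ} or from monotonicity \cite{JK,JLS}. Some hypothesis is necessary. Along any prescribed sequence of couplings, a generic continuous sampling function has energies with zero exponent \cite{BDJ}, and the exponent can be discontinuous in the energy even for Gevrey potentials \cite{XZ}.

Wang and You \cite{WY} recently extended the conducting half to the Weierstrass function
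\[
 W_{a,b}(x)=\sum_{j\geqslant0}a^j\cos(2\pi b^jx),\qquad b\in\{2,3,\dots\},\quad b^{-1}<a<1 .
\]
For almost every frequency, they proved that the spectrum is purely absolutely continuous at small coupling. They point out that this disproves, in that regime, a conjectured positivity of the Lyapunov exponent. What happens at large coupling was left open. The function $W_{a,b}$ has no derivative and no interval of monotonicity, so the methods above do not apply to it. In this paper we prove all three theorems of the insulating phase for $W_{a,b}$.

For $x,\alpha\in\T=\R/\Z$, a continuous real function $V$, and $\lambda>0$, let
\[
 [H_{x,\alpha,\lambda V}u]_n=u_{n+1}+u_{n-1}+\lambda V(x+n\alpha)u_n,\qquad
 S_E(x)=\begin{pmatrix}E-\lambda V(x)&-1\\1&0\end{pmatrix}.
\]
The Lyapunov exponent is
\[
 L(E)=L(\alpha,\lambda,E)=\lim_{n\to\infty}\frac1n\int_\T\log\|S_E(x+(n-1)\alpha)\cdots S_E(x)\|\,dx .
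\]
We write $\nu$ for the density of states measure, averaged over $x$, and $\cN(E)=\nu((-\infty,E])$. The restriction of the operator to a finite set $\Lambda\subset\Z$ is $H_\Lambda$. Lebesgue measure is $|\cdot|$, and $e(t)=e^{2\pi it}$.

\subsection{Potentials of Weierstrass type}

Fix $a,b$ as above and put $\beta=-\log a/\log b\in(0,1)$.

\begin{definition}\label{def:class}
The class $\cW_{a,b}$ consists of the functions
\[
 V(x)=\operatorname{Re}\sum_{j\geqslant0}c_j\,e(b^jx)+g(x),\qquad
 0<\inf_j a^{-j}|c_j|\leqslant\sup_j a^{-j}|c_j|<\infty,
\]
where $g$ is real and H\"older continuous on $\T$ with some exponent $\beta'\in(\beta,1]$.
\end{definition}

The class contains $\mu W_{a,b}+g$ for all $\mu\neq0$ and $g\in C^1(\T)$. It is invariant under $V\mapsto -V$, so taking $\lambda>0$ loses nothing. Since $ab>1$, its members satisfy
\begin{equation}\label{eq:holder}
 |V(x)-V(y)|\leqslant C|x-y|^\beta .
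\end{equation}
Throughout, $V\in\cW_{a,b}$ is fixed, $C$ and $c$ are positive constants depending only on $V$, and $\eta=1/100$.

\subsection{Main results}

Everything rests on a lower bound for the spacing of eigenvalues, valid at all couplings. Let $X_N(\alpha,\lambda)$ be the set of phases $x$ with the following property: for some union $\Lambda\subset[0,N-1]$ of at most two intervals, two eigenvalues of $H_\Lambda$, counted with multiplicity, are at distance less than $\exp(-N^{4/5})$.

\begin{theorem}[Level spacing]\label{thm:spacing}
There are $N_0$ and sets $\Omega_N\subset\T$, $N\geqslant N_0$, with $|\Omega_N|\leqslant e^{-N^\eta}$, such that
\[
 |X_N(\alpha,\lambda)|\leqslant e^{-N^\eta}\qquad\text{whenever }\alpha\notin\Omega_N\text{ and }|\log\lambda|\leqslant N^\eta .
\]
\end{theorem}

For $n\geqslant N_0$, let $\cF_n$ be the set of irrational $\alpha$ outside $\bigcup_{N\geqslant n}\Omega_N$. These sets increase with $n$, and
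\begin{equation}\label{eq:Fn}
 |\T\setminus\cF_n|\leqslant C\exp(-n^\eta/2).
\end{equation}
Hence $\cF=\bigcup_n\cF_n$ has full measure. It does not depend on the coupling.

\begin{theorem}[Lyapunov exponent and localization]\label{thm:main}
Let $\alpha\in\cF$.
\begin{enumerate}
\item There is $\lambda_1(\alpha)<\infty$ such that, for all $\lambda\geqslant\lambda_1(\alpha)$ and all $E\in\R$,
\[
 \Big|L(E)-\int_\T\log|\lambda V(x)-E|\,dx\Big|\leqslant C\lambda^{-c},\qquad L(E)\geqslant\log\lambda-C>0 .
\]
Moreover, $|\{\alpha:\lambda_1(\alpha)>\lambda\}|\leqslant C\exp(-\lambda^c)$.
\item The exponent is jointly continuous in $(\lambda,E)\in(0,\infty)\times\R$. For every $\lambda>0$ there is $C'=C'(V,\alpha,\lambda)$ such that, for $|E-E'|=\delta\in(0,\frac12)$,
\[
 |\cN(E)-\cN(E')|\leqslant C'|\log\delta|^{-5/4},\qquad |L(E)-L(E')|\leqslant C'|\log\delta|^{-1/4}.
\]
\item For every $\lambda>0$ and almost every $x$, the spectrum of $H_{x,\alpha,\lambda V}$ in the open set $\{E:L(E)>0\}$ is pure point. Every eigenfunction with eigenvalue $E$ in this set satisfies
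\[
 \lim_{|n|\to\infty}\frac{\log(|u_n|^2+|u_{n+1}|^2)}{2|n|}=-L(E).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Metal--insulator transition]\label{cor:transition}
For almost every $\alpha$ there are $0<\lambda_0\leqslant\lambda_1<\infty$ such that $H_{x,\alpha,\lambda W_{a,b}}$ has
\begin{enumerate}
\item purely absolutely continuous spectrum for every $x$, if $0<|\lambda|<\lambda_0$;
\item uniformly positive Lyapunov exponent, and a complete set of exponentially decaying eigenfunctions for almost every $x$, if $|\lambda|\geqslant\lambda_1$.
\end{enumerate}
\end{corollary}

The first assertion is \cite[Corollary 1.4]{WY}, and the second is new. The next theorem shows that $\lambda_0$ has to depend on $\alpha$, even if a null set of frequencies is discarded.

\begin{theorem}[Localization at every coupling]\label{thm:small}
Assume $g=0$ in Definition~\ref{def:class}. Let $\lambda>0$ and $\varepsilon>0$, and let $J\subset\T$ be a nonempty open interval. There are a set $\mathcal G\subset J\cap\cF$ of positive measure and a finite union of intervals $U\subset\R$ with $|U|<\varepsilon$ such that, for every $\alpha\in\mathcal G$,
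\[
 \nu(U)<\varepsilon,\qquad \inf_{E\notin U}L(\alpha,\lambda,E)>0 .
\]
In particular, for almost every $x$ the spectrum outside $U$ is pure point.
\end{theorem}

Problem 7.1 of \cite{WY} asks whether all cocycles near a given constant in an adapted Fourier algebra are almost reducible for every irrational frequency. Consider their algebra $\mathcal A^{(b)}_\sigma$, with norm $\|f\|_\sigma=\sum_n|\widehat f(n)|e^{\sigma\ell_b(n)}$. We need only that their length function satisfies $\ell_b(0)=0$ and $\ell_b(\pm b^j)\leqslant j+1$. As usual, almost reducibility means that a sequence of conjugates converges to a constant.

\begin{corollary}[The all-frequency problem]\label{cor:allfreq}
Let $0<\sigma<\log b$, $\varepsilon>0$, and $A=\big(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\big)$. For every $\alpha$ in a set of positive measure, there is $F\in\mathcal A^{(b)}_\sigma(\T,\mathrm{sl}(2,\R))$ with $\|F\|_\sigma<\varepsilon$ such that $(\alpha,Ae^F)$ is not almost reducible, even in the $C^0$ topology.
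\end{corollary}

\subsection{Significance of the results}

Earlier results for rough sampling functions either exclude energies or let the potential vary. For H\"older potentials, Chan, Goldstein, and Schlag \cite{CGS} proved positivity at large coupling outside a small set of energies, and localization outside a further null set of energies, which may carry spectral measure. Kr\"uger \cite{Kr} and Shamis and Spencer \cite{SS} proved positivity outside small sets of energies for general ergodic potentials. Chulaevsky \cite{Ch} and Chulaevsky and Sodin \cite{CS} proved localization at large coupling for randomly chosen sampling functions. Here the function is fixed and no energy is excluded. We know of no earlier explicit nowhere differentiable potential over a rotation for which both phases have been established.

Theorem~\ref{thm:small} marks a real difference from the analytic theory, where the threshold for absolutely continuous spectrum is uniform over Diophantine frequencies \cite{BJ}. In this respect the one-frequency Weierstrass model resembles Bourgain's two-frequency example \cite{Bo}.

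We briefly explain the method. By the Craig--Simon bound \cite{CrS}, an interval of length $e^{-t}$ has density of states $O(1/t)$. This just fails to be integrable in $t$, and integrability is what the Thouless formula needs. Theorem~\ref{thm:spacing} improves the bound to $O(t^{-5/4})$.

To prove that theorem, we reveal the base-$b$ digits of $x$ and $\alpha$ in blocks and follow a cluster of nearly equal eigenvalues. To first order, the $j$th mode of $V$ splits the cluster by $a^j|\widehat p(b^j\alpha)|$, where $\widehat p$ is a trigonometric polynomial of degree less than $N$ determined by the earlier digits. A Remez inequality shows that $|\widehat p|\geqslant e^{-C\sqrt N}$ on a set of measure about $N^{-1/2}$. So roughly $\sqrt N$ new digits of $\alpha$ produce a usable mode, and roughly $\sqrt N$ new digits of $x$ then split the cluster with a fixed probability. Since clusters are small, far fewer than $N$ digits suffice to separate all eigenvalues.

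Several ingredients have antecedents. Successive splitting of clusters was used for random operators by Dietlein and Elgart \cite{DE}, and Imbrie \cite{Im} moved eigenvalues scale by scale using discrete disorder. Level spacing is the input to the localization method of Elgart and Klein \cite{EK}. The bound \eqref{eq:remez} is a form of the classical Remez inequality \cite{BE}. Estimating nonresonant determinants through the eigenvalue counting function follows \cite{JK}, and the final elimination of double resonances follows the pattern of \cite{BG}. The new point is the use of the digits of the frequency, which requires no independence between different sites.

\section{Digits and lacunary series}

Identify $\T$ with $[0,1)$. An \emph{$m$-cell} is an interval $[kb^{-m},(k+1)b^{-m})$. The left endpoint of the $m$-cell containing $x$ is denoted by $x^{(m)}$. For a finitely supported real sequence $p$, let $\widehat p(\omega)=\sum_np_ne(n\omega)$.

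\subsection{Oscillation on cells}

One nonnegligible mode prevents a weighted sum of translates of $V$ from being small on most of a cell.

\begin{lemma}\label{lem:osc}
There are constants $C_1,c_1>0$ with the following property. Let $\alpha\in\T$, $A\in\R$, $\|p\|_1\leqslant2$, $0<\tau\leqslant1$, and $m\geqslant0$. Suppose that
\[
 |\widehat p(b^j\alpha)|\geqslant\tau\qquad\text{for some }j\geqslant m+C_1\log(2/\tau).
\]
Then $f(x)=A+\sum_np_nV(x+n\alpha)$ satisfies, on every $m$-cell $I$,
\[
 |\{x\in I:|f(x)|\geqslant c_1\tau a^j\}|\geqslant c_1|I| .
\]
\end{lemma}

\begin{proof}
Write
\[
 f(x)=A+\operatorname{Re}\sum_{l\geqslant0}a^ld_l\,e(b^lx)+G(x),\qquad d_l=a^{-l}c_l\,\widehat p(b^l\alpha),
\]
where $G(x)=\sum_np_ng(x+n\alpha)$. Then $|d_l|\leqslant C$, $|d_j|\geqslant c\tau$, and the $\beta'$-H\"older seminorm of $G$ is at most $C$. Let $k$ maximize $2^l|d_l|$ over $0\leqslant l\leqslant j$. Then
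\begin{equation}\label{eq:dominant}
 |d_k|\geqslant c\tau,\qquad k\geqslant j-\log_2(C/\tau),\qquad |d_{k-i}|\leqslant2^i|d_k|\quad(1\leqslant i\leqslant k).
\end{equation}

Put $\theta=b^{-k-1}$ and $\Delta f(x)=f(x+\theta)-f(x)$. The operator $\Delta$ annihilates constants and all modes with $l>k$. It multiplies the mode $l=k-i$ by a number of modulus $2\sin(\pi b^{-1-i})$. Since $\sin(y/b)\leqslant2^{-1/2}\sin y$ for $0<y\leqslant\pi/2$, this modulus is at most $2^{-i/2}\cdot2\sin(\pi/b)$. Fix an integer $r=r(a)$ with $\sum_{i\geqslant1}(2/a)^i2^{-ri/2}\leqslant\frac18$, and set $M=a^k|d_k|(2\sin(\pi/b))^r$. By \eqref{eq:dominant}, for some $\varphi\in\R$,
\[
 |\Delta^rf(x)-M\cos(2\pi b^kx+\varphi)|\leqslant M/8+Ca^kb^{-(\beta'-\beta)k}.
\]
We have $M\geqslant c\tau a^k\geqslant c\tau a^j$. If $C_1$ is large enough, \eqref{eq:dominant} shows that the last term above is at most $M/8$, that $k\geqslant m$, and that $r\theta\leqslant|I|/6$.

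The cosine has modulus at least $\frac12$ on two thirds of $I$. So the points $x\in I$ with $x+r\theta\in I$ and $|\Delta^rf(x)|\geqslant M/4$ have measure at least $|I|/2$. For each of them, one of the values $|f(x+l\theta)|$, $0\leqslant l\leqslant r$, is at least $2^{-r-2}M$. Hence $|f|\geqslant2^{-r-2}M$ on a subset of $I$ of measure at least $|I|/(2r+2)$.
\end{proof}

\begin{corollary}\label{cor:level}
The oscillation of $V$ on every $m$-cell is at least $ca^m$. There is $\kappa\in(0,1]$ such that
\begin{equation}\label{eq:sublevel}
 |\{x:|V(x)-y|<\delta\}|\leqslant C\delta^\kappa\qquad(y\in\R,\ \delta>0).
\end{equation}
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:osc} with $p=\delta_0$, $\tau=1$, and $A=-y$. For every $y$, each $m$-cell contains a point where $|V-y|\geqslant ca^m$. This gives the first claim. By \eqref{eq:holder}, there is $r$ such that each $m$-cell contains an $(m+r)$-cell on which $|V-y|\geqslant ca^m/2$. Using this for $m=0,r,\dots,(k-1)r$, we get $|\{|V-y|<ca^{kr}/2\}|\leqslant(1-b^{-r})^k$. This implies \eqref{eq:sublevel}.
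\end{proof}

\subsection{Good cells of a polynomial}

From here to the end of Section~\ref{sec:iteration}, $N$ is larger than a constant depending on $V$, and
\[
 s=N^{1/2},\qquad K=\lceil N^{0.52}\rceil,\qquad h=\lceil5\log_bN\rceil .
\]
To $p=(p_0,\dots,p_{N-1})\in\R^N\setminus\{0\}$ we associate $P(z)=\sum_np_nz^n$. An $h$-cell with left endpoint $\omega_0$ is \emph{$p$-good} if, at $z_0=e(\omega_0)$,
\begin{equation}\label{eq:good}
 |P(z_0)|\geqslant\tfrac12e^{-2s}\|p\|_2,\qquad |P^{(l)}(z_0)|\leqslant N^{4l}|P(z_0)|\quad(1\leqslant l<N).
\end{equation}
After squaring, these are $N$ quadratic inequalities in $p$. This will allow us to count the possible collections of good cells.

\begin{lemma}\label{lem:good}
On every $p$-good cell, $|\widehat p|\geqslant\frac14e^{-2s}\|p\|_2$. The $p$-good cells have total measure at least $s/(10N)$.
\end{lemma}

\begin{proof}
If the derivative bounds in \eqref{eq:good} hold, Taylor's formula gives
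\begin{equation}\label{eq:taylor}
 |P(e(\omega))-P(z_0)|\leqslant(e^{2\pi/N}-1)|P(z_0)|\leqslant\tfrac12|P(z_0)|
\end{equation}
throughout the cell. The first claim follows.

Let $P_*=\max_{|z|=1}|P|\geqslant\|p\|_2$ and $G=\{\omega:|\widehat p(\omega)|>e^{-2s}P_*\}$. Put $r=e^{-s/N}$. By the maximum principle for $z^{-N}P(z)$ on $|z|\geqslant r$, there is $\zeta$ with $|\zeta|=r$ and $|P(\zeta)|\geqslant e^{-s}P_*$. If $\pi_\zeta$ is the Poisson measure at $\zeta$, subharmonicity of $\log|P/P_*|$ gives $-s\leqslant-2s(1-\pi_\zeta(G))$. Thus $\pi_\zeta(G)\geqslant\frac12$. The density of $\pi_\zeta$ is at most $2/(1-r)\leqslant4N/s$, so
\begin{equation}\label{eq:remez}
 |G|\geqslant s/(8N).
\end{equation}

Remove from $G$ all $\omega$ for which $e(\omega)$ is within $2N^{-3}$ of a zero of $P$. This costs measure $O(N^{-2})$. Consider a remaining $\omega$ and the point $z_0$ belonging to its cell. The distance from $z_0$ to the zeros is at least $N^{-3}$, so the factorization of $P$ gives $|P^{(l)}(z_0)/P(z_0)|\leqslant N^l N^{3l}$. By \eqref{eq:taylor}, $|P(z_0)|\geqslant\frac23|\widehat p(\omega)|$. Hence the cell is good.
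\end{proof}

\subsection{Active pairs}

Fix $y,\omega\in\T$ and an interval $J\subset[0,N-1]$. Let $u^J(E,\lambda)\in\R^N$ vanish outside $J$ and agree on $J$ with the solution of $H_{y,\omega,\lambda V}u=Eu$ with $u_{\min J-1}=0$ and $u_{\min J}=1$. Its entries are polynomials in $(E,\lambda)$ of degree less than $N$. Let $\mathcal P(y,\omega)$ be the set of all nonzero vectors
\begin{equation}\label{eq:family}
 p=t_1u^2+t_2uu'+t_3u'^2,\qquad u=u^J(E,\lambda),\quad u'=u^{J'}(E',\lambda).
\end{equation}
Products are taken entrywise, $J,J'$ range over all intervals, and $(E,E',\lambda,t_1,t_2,t_3)$ ranges over $\R^6$.

\begin{definition}
The pair $(x,\alpha)$ is \emph{$m$-active} if, for every $p\in\mathcal P(x^{(m)},\alpha^{(m)})$, there is $j\in[m+K,m+2K]$ such that $b^j\alpha\bmod1$ lies in a $p$-good cell.
\end{definition}

This property does not involve the coupling. It depends only on the $m$-cell of $x$ and on finitely many digits of $\alpha$.

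\begin{proposition}\label{prop:active}
For every $m\geqslant0$ and every $x$, the set of $\alpha$ for which $(x,\alpha)$ is not $m$-active has measure at most $\exp(-N^{0.015})$.
\end{proposition}

\begin{proof}
We use the bound of Warren and Pollack--Roy \cite[Theorem 6.2.1]{Ma}: for $n\geqslant d\geqslant2$, a family of $n$ real polynomials of degree at most $D$ in $d$ variables realizes at most $(50Dn/d)^d$ sign vectors in $\{-,0,+\}^n$.

Condition on $\alpha^{(m)}$. For fixed $J,J'$ in \eqref{eq:family}, the collection of $p$-good cells is determined by the signs of $Nb^h\leqslant bN^6$ polynomials of degree at most $4N$ in six variables. There are at most $N^4$ pairs $(J,J')$. So at most $N^{50}$ different collections occur as $p$ ranges over $\mathcal P(x^{(m)},\alpha^{(m)})$.

For $j=m+K+lh$ with $0\leqslant l\leqslant K/h$, the $h$-cells containing $b^j\alpha$ are determined by disjoint blocks of digits after the $m$th. They are therefore independent and uniformly distributed. By Lemma~\ref{lem:good}, the probability that they all miss one of the collections is at most
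\[
 N^{50}\Big(1-\frac{s}{10N}\Big)^{K/h}\leqslant N^{50}\exp\Big(-\frac{N^{0.02}}{10h}\Big)\leqslant\exp(-N^{0.015}).\qedhere
\]
\end{proof}

\section{One splitting step}

Eigenvalues are listed in increasing order, with multiplicity. For an interval of indices $\cC=\{i_-,\dots,i_+\}$, the \emph{inner gaps} are the numbers $E_{l+1}-E_l$ with $i_-\leqslant l<i_+$. The \emph{outer gaps} are $E_{i_-}-E_{i_--1}$ and $E_{i_++1}-E_{i_+}$, whenever they are defined. The \emph{width} is $E_{i_+}-E_{i_-}$.

\subsection{Two matrix estimates}

The first estimate is a finite-volume form of the Craig--Simon bound.

\begin{lemma}\label{lem:count}
Let $\Lambda\subset[0,N-1]$ be a union of at most two intervals, and let $B=3+\lambda\|V\|_\infty$. An interval of length $\delta<1$ contains at most $2+2N\log(2B)/|\log\delta|$ eigenvalues of $H_\Lambda$.
\end{lemma}

\begin{proof}
It suffices to treat one component, say $[1,n]$, and add the results. Suppose the interval contains $k\geqslant1$ eigenvalues, one of which is $E$. Let $D_l=\det(E-H_{[1,l]})$. The vector $(D_n,D_{n-1})=(0,D_{n-1})$ is the image of $(1,0)$ under $n$ unimodular matrices of norm at most $2B$. Hence $|D_{n-1}|\geqslant(2B)^{-n}$. By interlacing, $H_{[1,n-1]}$ has at least $k-1$ eigenvalues in the interval, so $|D_{n-1}|\leqslant\delta^{k-1}(2B)^n$. Thus $k\leqslant1+2n\log(2B)/|\log\delta|$.
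\end{proof}

\begin{lemma}\label{lem:compress}
Let $H^0,H$ be real symmetric matrices. Suppose that the outer gaps of $\cC$ for $H^0$ are at least $\gamma>0$, and that $\|H-H^0\|\leqslant\rho\leqslant\gamma/4$. Let $\varphi,\varphi'$ be real unit vectors in the span of the eigenvectors of $H^0$ with indices in $\cC$. Then the width of $\cC$ for $H$ is at least
\[
 |\langle\varphi,H\varphi\rangle-\langle\varphi',H\varphi'\rangle|-4\rho^2/\gamma .
\]
\end{lemma}

\begin{proof}
Put $\mu=\langle\varphi,H\varphi\rangle\geqslant E_{i_-}(H^0)-\rho$. Let $v$ lie in the span of the eigenvectors of $H^0$ with indices less than $i_-$. Then $|\langle\varphi,Hv\rangle|\leqslant\rho\|v\|$ and $\langle v,Hv\rangle\leqslant(\mu-\gamma/2)\|v\|^2$. For $u=t\varphi+v$, this gives
\[
 \langle u,Hu\rangle-\mu\|u\|^2\leqslant2|t|\rho\|v\|-\tfrac\gamma2\|v\|^2\leqslant2t^2\rho^2/\gamma .
\]
Such vectors $u$ form a space of dimension $i_-$. By the min-max principle, $E_{i_-}(H)\leqslant\mu+2\rho^2/\gamma$. Applying this to $-H$ gives $E_{i_+}(H)\geqslant\mu-2\rho^2/\gamma$. The same two bounds hold for $\varphi'$, and the lemma follows.
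\end{proof}

\subsection{The one-step estimate}

Define
\[
 T=\lceil N^{0.27}\rceil,\qquad m_t=6K(T+t),\qquad \delta_t=\lambda a^{m_t-3K}\qquad(0\leqslant t\leqslant T).
\]
Fix $\alpha$, $\lambda$, a union $\Lambda\subset[0,N-1]$ of at most two intervals, and an index $1\leqslant i<\#\Lambda$. Write $H(x)$ for the restriction of $H_{x,\alpha,\lambda V}$ to $\Lambda$, and $E_l(x)$ for its eigenvalues.

If $E_{i+1}(x)-E_i(x)<\delta_t$, let $\cC_t(x)$ be the largest interval of indices containing $i$ and $i+1$ whose inner gaps are all less than $\delta_t$. This is the cluster of the $i$th gap at step $t$. For $t<T$, the phases at which it fails to split form the set
\[
 Z_t=\{x:E_{i+1}(x)-E_i(x)<\delta_{t+1},\ \cC_{t+1}(x)=\cC_t(x)\}.
\]
Let $\widetilde Z_t$ be the union of the $m_{t+1}$-cells that meet $Z_t$.

\begin{proposition}\label{prop:step}
Let $I$ be an $m_t$-cell such that $(x,\alpha)$ is $m_t$-active for $x\in I$. Then $|\widetilde Z_t\cap I|\leqslant(1-c_1)|I|$.
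\end{proposition}

\begin{proof}
Write $m=m_t$. Let $H^0$ be the restriction of $H_{x^{(m)},\alpha^{(m)},\lambda V}$ to $\Lambda$; it is the same matrix for all $x\in I$. By \eqref{eq:holder},
\[
 \|H(x)-H^0\|\leqslant\rho\coloneqq C\lambda Na^m=CNa^{3K}\delta_t\qquad(x\in I).
\]
We may assume that $Z_t$ meets $I$. For $x'\in Z_t\cap I$, the inner gaps of $\cC_t(x')$ for $H^0$ are less than $\delta_{t+1}+2\rho<\delta_t/2$. Its outer gaps for $H^0$ are at least $\delta_t-2\rho\geqslant\delta_t/2$. So $\cC_t(x')$ is determined by $H^0$. It is one and the same interval $\cC$ for all $x'\in Z_t\cap I$.

If $x\in\widetilde Z_t\cap I$, there is such an $x'$ with $\|H(x)-H(x')\|\leqslant C\lambda a^{m_{t+1}}=Ca^{3K}\delta_{t+1}$. Therefore
\begin{equation}\label{eq:narrow}
 \text{the width of $\cC$ for $H(x)$ is at most }2N\delta_{t+1}\qquad(x\in\widetilde Z_t\cap I).
\end{equation}

We now show that the width is much larger on a fixed proportion of $I$. Choose a real orthonormal eigenbasis of $H^0$ in which each vector is supported on one component of $\Lambda$. Let $\psi,\psi'$ be the vectors with indices $i,i+1$. Each is a multiple of some $u^J(E,\lambda)$. There is a site $n_0$ with $\psi_{n_0}^2+\psi_{n_0}'^2\geqslant2/N$. Rotate $(\psi,\psi')$ to an orthonormal pair $(\varphi,\varphi')$ with $\varphi'_{n_0}=0$, and set $p=\varphi^2-\varphi'^2$. Then
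\[
 p\in\mathcal P(x^{(m)},\alpha^{(m)}),\qquad \|p\|_1\leqslant2,\qquad \|p\|_2\geqslant p_{n_0}\geqslant2/N .
\]
By activity and Lemma~\ref{lem:good}, there is $j\in[m+K,m+2K]$ with $|\widehat p(b^j\alpha)|\geqslant e^{-3s}$. Also, for a constant $A$ coming from the hopping terms,
\[
 \langle\varphi,H(x)\varphi\rangle-\langle\varphi',H(x)\varphi'\rangle=\lambda\Big(A+\sum_np_nV(x+n\alpha)\Big).
\]
Since $K/s\to\infty$, Lemma~\ref{lem:osc} applies with $\tau=e^{-3s}$. Combine it with Lemma~\ref{lem:compress} for $\gamma=\delta_t/2$. On a subset of $I$ of measure at least $c_1|I|$, the width of $\cC$ for $H(x)$ is at least
\[
 c_1\lambda e^{-3s}a^{m+2K}-8\rho^2/\delta_t\geqslant\big(c_1e^{-3s}a^{-K}-CN^2\big)\delta_{t+1}>2N\delta_{t+1}.
\]
By \eqref{eq:narrow}, this subset is disjoint from $\widetilde Z_t$.
\end{proof}

\section{The iteration}\label{sec:iteration}

A cluster can split only as many times as it has elements, and $T$ is much larger than that number.

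\begin{proof}[Proof of Theorem~\ref{thm:spacing}]
Let $Y(\alpha)$ be the set of $x$ such that $(x,\alpha)$ fails to be $m_t$-active for some $0\leqslant t<T$. Define
\[
 \Omega_N=\{\alpha:|Y(\alpha)|>\tfrac12e^{-N^\eta}\}.
\]
By Proposition~\ref{prop:active}, Fubini's theorem, and Markov's inequality,
\[
 |\Omega_N|\leqslant2T\exp(N^\eta-N^{0.015})\leqslant e^{-N^\eta}.
\]

Let $\alpha\notin\Omega_N$ and $|\log\lambda|\leqslant N^\eta$. Since $KT$ is of order $N^{0.79}$,
\[
 \delta_T\geqslant\exp(-N^{4/5}),\qquad N\delta_0\leqslant\exp(-cN^{0.79}).
\]
Fix $\Lambda$ and $i$. Let $Z_t'$ be the set of $x\in\widetilde Z_t$ for which $(x,\alpha)$ is $m_t$-active. It is a union of $m_{t+1}$-cells. By Proposition~\ref{prop:step}, it occupies at most a proportion $1-c_1$ of every $m_t$-cell. Induction on the largest element of $\mathcal T$ gives
\begin{equation}\label{eq:product}
 \Big|\bigcap_{t\in\mathcal T}Z_t'\Big|\leqslant(1-c_1)^{\#\mathcal T}\qquad\text{for every }\mathcal T\subset\{0,\dots,T-1\}.
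\end{equation}

Suppose $x\notin Y(\alpha)$ and $E_{i+1}(x)-E_i(x)<\delta_T$. Then $\cC_0(x)\supset\cC_1(x)\supset\dots\supset\cC_T(x)$ are all defined. The first cluster has width less than $N\delta_0$. By Lemma~\ref{lem:count}, it has at most
\[
 k\coloneqq\lceil CN^{1+\eta-0.79}\rceil=\lceil CN^{0.22}\rceil
\]
elements. So at most $k$ of the inclusions are strict, and $x\in Z_t'$ for all but at most $k$ values of $t$. By \eqref{eq:product}, the set of such $x$ has measure at most
\[
 (T+1)^k(1-c_1)^{T-k}\leqslant\exp(-cN^{0.27}).
\]
There are at most $N^5$ pairs $(\Lambda,i)$. Hence
\[
 |X_N(\alpha,\lambda)|\leqslant|Y(\alpha)|+N^5\exp(-cN^{0.27})\leqslant e^{-N^\eta}.\qedhere
\]
\end{proof}

\section{Lyapunov exponent and spectral results}

\subsection{The density of states}

We recall some standard facts; see \cite{DF}. Let $n_\Lambda(x,E)$ be the number of eigenvalues of $H_\Lambda$ in $(-\infty,E]$. Cutting one bond is a perturbation with one positive and one negative eigenvalue. It changes $n_\Lambda$ by at most one, and the number of eigenvalues in an interval by at most two. Consequently, for every $\alpha$ and $N$,
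\begin{equation}\label{eq:ids}
 \Big|\cN(E)-\frac1N\int_\T n_{[0,N-1]}(x,E)\,dx\Big|\leqslant\frac1N .
\end{equation}
For irrational $\alpha$, unique ergodicity implies that the normalized eigenvalue counting measures of long intervals converge weakly to $\nu$, uniformly in $x$.

For a compactly supported probability measure $\mu$ and $r\geqslant0$, put
\[
 \Phi_\mu^r(E)=\int\log\max\{|E-E'|,r\}\,d\mu(E').
\]
The Thouless formula states that $L=\Phi_\nu^0$. It also holds for rational $\alpha$, by averaging over $x$. Writing $B(E,\rho)=(E-\rho,E+\rho)$, Fubini's theorem gives
\begin{equation}\label{eq:truncation}
 \Phi_\mu^r(E)-\Phi_\mu^0(E)=\int_0^r\mu(B(E,\rho))\,\frac{d\rho}{\rho}.
\end{equation}

\begin{proposition}\label{prop:dini}
Let $\alpha\in\cF_n$ and $|\log\lambda|\leqslant n^\eta$. For all $t\geqslant n$ and all $E\in\R$,
\[
 \nu(B(E,e^{-t}))\leqslant Ct^{-5/4},\qquad 0\leqslant\Phi_\nu^{e^{-t}}(E)-L(E)\leqslant Ct^{-1/4}.
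\]
\end{proposition}

\begin{proof}
Take $N=\lfloor(t-1)^{5/4}\rfloor\geqslant n$, so that $2e^{-t}\leqslant\exp(-N^{4/5})$. If $x\notin X_N$, then $H_{[0,N-1]}$ has at most one eigenvalue in $(E-e^{-t},E+e^{-t}]$. By \eqref{eq:ids} and Theorem~\ref{thm:spacing}, this interval has $\nu$-measure at most $3/N+e^{-N^\eta}$. This proves the first bound, and the second follows from \eqref{eq:truncation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(2)]
The estimate for $\cN$ is contained in Proposition~\ref{prop:dini}. For $r>0$, the function $\Phi_\nu^r$ is jointly continuous in $(\lambda,E)$, because $\nu$ depends weakly continuously on $\lambda$. By Proposition~\ref{prop:dini}, it converges to $L$ as $r\to0$, uniformly in $E$ and locally uniformly in $\lambda$. Thus $L$ is jointly continuous. Finally, $\Phi_\nu^r$ is $r^{-1}$-Lipschitz in $E$, and the choice $r=\delta^{1/2}$ gives the stated modulus.
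\end{proof}

\subsection{Large coupling}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(1)]
Let $\kappa$ be as in \eqref{eq:sublevel} and put $n=\lfloor\lambda^{\kappa/2}\rfloor$. If $\lambda$ exceeds a constant depending on $V$, then $n\geqslant N_0$ and $\log\lambda\leqslant n^\eta$. Assume this, and assume $\alpha\in\cF_n$.

Let $\mu$ be the distribution of $\lambda V(x)$. The hopping term has norm at most $2$, so the min-max principle gives
\[
 \mu((-\infty,E-2])\leqslant\cN(E)\leqslant\mu((-\infty,E+2]).
\]
Thus the quantile functions of $\mu$ and $\nu$ differ by at most $2$. Together with \eqref{eq:sublevel}, this yields
\[
 |\Phi_\nu^r-\Phi_\mu^r|\leqslant\frac2r,\qquad \mu(B(E,\rho))\leqslant C\Big(\frac\rho\lambda\Big)^\kappa,\qquad \nu(B(E,\rho))\leqslant C\Big(\frac{\rho+2}\lambda\Big)^\kappa .
\]
Take $r=\lambda^{1/2}$. By \eqref{eq:truncation}, $0\leqslant\Phi_\mu^r-\Phi_\mu^0\leqslant C\lambda^{-\kappa/2}$. For $\nu$, split the integral in \eqref{eq:truncation} at $\rho=e^{-n}$ and $\rho=1$, and use Proposition~\ref{prop:dini} on the first piece:
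\[
 0\leqslant\Phi_\nu^r-L\leqslant Cn^{-1/4}+Cn\lambda^{-\kappa}+C\lambda^{-\kappa/2}.
\]
Altogether, $|L(E)-\Phi_\mu^0(E)|\leqslant C\lambda^{-\kappa/8}$ for every $E$. By \eqref{eq:sublevel},
\[
 \Phi_\mu^0(E)=\log\lambda+\int_\T\log|V(x)-E/\lambda|\,dx\geqslant\log\lambda-C .
\]
The sets $\cF_n$ increase, so each $\alpha\in\cF$ satisfies our assumption for all large $\lambda$. This defines $\lambda_1(\alpha)$, and the measure estimate follows from \eqref{eq:Fn}.
\end{proof}

\subsection{Anderson localization}

Fix $\alpha\in\cF$ and $\lambda>0$. Write
\[
 D_\Lambda=\det(E-H_\Lambda),\qquad \Delta_R=\exp(-(2R+1)^{4/5}).
\]
We first show that a box whose spectrum avoids $E$ has a determinant of the expected size. It is important that the exceptional set of phases does not depend on $E$.

\begin{lemma}\label{lem:det}
For almost every $x$, the following holds for every $E\in\R$, every $\varepsilon>0$, and all $R\geqslant R_0(x,E,\varepsilon)$. If $\Lambda\subset[-R,R]$ is an interval with $\#\Lambda\geqslant\varepsilon R$ and $\dist(E,\spec H_\Lambda)\geqslant\Delta_R/2$, then
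\[
 \log|D_\Lambda|\geqslant(\#\Lambda)L(E)-\varepsilon R .
\]
\end{lemma}

\begin{proof}
Let $\chi_l$ be the indicator function of $X_{2^l}(\alpha,\lambda)$, and put $\Psi_{l_0}=\sum_{l\geqslant l_0}4^l\chi_l$. By Theorem~\ref{thm:spacing}, these functions are integrable and $\int\Psi_{l_0}\to0$ as $l_0\to\infty$. We take any $x$ at which the two-sided Birkhoff averages of every $\Psi_{l_0}$ converge to its integral.

Let $E_j$ be the eigenvalues of $H_\Lambda$, and let $k(t)=\#\{j:|E_j-E|<e^{-t}\}$. With $t_l=2^{4l/5}+1$,
\begin{equation}\label{eq:detsplit}
 \log|D_\Lambda|=\sum_j\log\max\{|E-E_j|,e^{-t_{l_0}}\}-\int_{t_{l_0}}^\infty k(t)\,dt .
\end{equation}
For fixed $l_0$, weak convergence of the counting measures and the inequality $\Phi_\nu^r\geqslant L$ show that the sum is at least $(\#\Lambda)L(E)-o(R)$.

If $2^l>2R$, then $k(t_l)=0$ by hypothesis. If $2^l\leqslant2R$, cut $\Lambda$ into at most $5R2^{-l}$ consecutive pieces of length at most $2^l$. A piece starting at $n$ has at most one eigenvalue in $B(E,e^{-t_l})$, unless $x+n\alpha\in X_{2^l}$. Each cut changes the count by at most two. Hence
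\[
 k(t_l)\leqslant15R\,2^{-l}+2^l\sum_{|n|\leqslant R}\chi_l(x+n\alpha).
\]
The function $k$ is nonincreasing and $t_{l+1}-t_l\leqslant2^{4l/5}$. So the integral in \eqref{eq:detsplit} is at most
\[
 CR\,2^{-l_0/5}+\sum_{|n|\leqslant R}\Psi_{l_0}(x+n\alpha).
\]
This is less than $\varepsilon R/2$ if we choose first $l_0$ and then $R$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(3)]
By Theorem~\ref{thm:spacing} and the Borel--Cantelli lemma, almost every $x$ satisfies
\begin{equation}\label{eq:nodouble}
 x-R\alpha\notin X_{2R+1}(\alpha,\lambda)\qquad\text{for all large }R .
\end{equation}
Fix such an $x$ for which Lemma~\ref{lem:det} also holds. By Schnol's theorem, the spectral measures are carried by the energies admitting a nonzero polynomially bounded solution. Let $u$ be such a solution at an energy $E$ with $L=L(E)>0$. It suffices to prove that $u$ decays at the stated rate, since there are only countably many eigenvalues.

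Fix $0<\varepsilon<\min\{1,L\}/10$. By Furman's theorem \cite{Fu}, the $n$-step transfer matrices at $E$ have norm at most $C'e^{(L+\varepsilon)n}$, uniformly in the phase. Here $C'$ may depend on everything fixed so far. The determinant of an interval is an entry of its transfer matrix, so it obeys the same bound. For $n\in\Lambda=[n_1,n_2]$ and $D_\Lambda\neq0$, Cramer's rule gives
\begin{equation}\label{eq:cramer}
 |u_n|\leqslant\frac{|D_{[n+1,n_2]}|\,|u_{n_1-1}|+|D_{[n_1,n-1]}|\,|u_{n_2+1}|}{|D_\Lambda|}.
\end{equation}

For large $n>0$, let
\[
 R=2n,\qquad r=\lceil\varepsilon R\rceil,\qquad \Lambda_1=[-r,r],\qquad \Lambda_2=[r+2,R].
\]
Suppose that $\dist(E,\spec H_{\Lambda_1})\geqslant\Delta_R/2$. Lemma~\ref{lem:det}, with $\varepsilon^2$ in place of $\varepsilon$, gives $\log|D_{\Lambda_1}|\geqslant(2r+1)L-\varepsilon r$. Then \eqref{eq:cramer} gives
\[
 |u_0|+|u_1|\leqslant C'r^{C'}e^{-(L-2\varepsilon)r},
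\]
which is impossible for large $n$ because $u\neq0$. Thus $E$ is within $\Delta_R/2$ of $\spec H_{\Lambda_1}$.

The two intervals are not adjacent, so $H_{\Lambda_1\cup\Lambda_2}=H_{\Lambda_1}\oplus H_{\Lambda_2}$. By \eqref{eq:nodouble}, their spectra are at distance at least $\Delta_R$. Therefore $\dist(E,\spec H_{\Lambda_2})\geqslant\Delta_R/2$. Lemma~\ref{lem:det} and \eqref{eq:cramer} now yield
\[
 |u_n|\leqslant C'n^{C'}\exp\big((L+\varepsilon)n-(2n-r-1)L+2\varepsilon n\big).
\]
Letting $n\to\infty$ and then $\varepsilon\to0$, we obtain $\limsup n^{-1}\log|u_n|\leqslant-L$. Negative $n$ are treated in the same way. The matching lower bound follows from Furman's estimate, since a unimodular $2\times2$ matrix and its inverse have the same norm.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transition}]
Apply Theorem~\ref{thm:main} to $\pm W_{a,b}$, and intersect the two sets of frequencies with the full measure set in \cite[Corollary 1.4]{WY}.
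\end{proof}

\section{Small coupling via rational frequencies}

In this section $\lambda>0$ is fixed but arbitrary, and we display the frequency as a subscript. We show that $L_\alpha$ is close to $L_{\alpha_0}$ for most $\alpha$ near a rational $\alpha_0$. We then find rationals at which $L_{\alpha_0}$ has only finitely many zeros.

\subsection{Approximate continuity at rationals}

\begin{proposition}\label{prop:rational}
Let $\alpha_0$ be rational. The functions $\cN_{\alpha_0}$ and $L_{\alpha_0}$ are continuous. There is $C'=C'(V,\lambda,\alpha_0)$ such that, for all small $\delta>0$,
\[
 \sup_E|\cN_\alpha-\cN_{\alpha_0}|\leqslant C'\delta^{\beta/4},\qquad \sup_E|L_\alpha-L_{\alpha_0}|\leqslant C'\delta^{\beta/32},
\]
whenever $|\alpha-\alpha_0|\leqslant\delta$ and $\alpha\in\cF_n$, where $n=\lfloor\delta^{-\beta/8}\rfloor$.
\end{proposition}

\begin{proof}
Let $q$ be the denominator of $\alpha_0$. For each $x$, the integrated density of states of the periodic operator is constant in the gaps. On each of the $q$ bands it equals a constant plus $\pm(\pi q)^{-1}\arccos(\mathcal D_x/2)$, where $\mathcal D_x(E)$ is the trace of the transfer matrix over a period. Since $\mathcal D_x$ is Lipschitz on the spectrum's convex hull, uniformly in $x$, the average $\cN_{\alpha_0}$ is $\frac12$-H\"older. By \eqref{eq:truncation},
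\begin{equation}\label{eq:periodictail}
 0\leqslant\Phi^r_{\nu_{\alpha_0}}-L_{\alpha_0}\leqslant C'r^{1/2}.
\end{equation}
In particular, $L_{\alpha_0}$ is continuous.

Take $N=\lceil\delta^{-1/2}\rceil$. By \eqref{eq:holder}, the matrices $H_{[0,N-1]}$ at frequencies $\alpha$ and $\alpha_0$ differ in norm by at most $C'\delta^{\beta/2}$. The first estimate follows from \eqref{eq:ids} and the H\"older continuity of $\cN_{\alpha_0}$.

Put $r=e^{-n}$. On a fixed interval containing both spectra, the function $E'\mapsto\log\max\{|E-E'|,r\}$ has total variation at most $C'n$, uniformly in $E$. Integration by parts gives
\[
 |\Phi^r_{\nu_\alpha}-\Phi^r_{\nu_{\alpha_0}}|\leqslant C'n\delta^{\beta/4}\leqslant C'\delta^{\beta/8}.
\]
Combining this with \eqref{eq:periodictail} and Proposition~\ref{prop:dini} proves the second estimate.
\end{proof}

By \eqref{eq:Fn}, the frequencies excluded here have measure $O(\exp(-\delta^{-c}))$, which is negligible compared with $\delta$.

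\subsection{Frequencies with terminating expansions}

\begin{lemma}\label{lem:finite}
Assume $g=0$. Let $\alpha_0=p/q$ with $q=b^m$ and $\gcd(p,q)=1$. If $m\geqslant m_*(V,\lambda)$, then $L_{\alpha_0}$ has finitely many zeros.
\end{lemma}

\begin{proof}
Write $V=V_m+w$, where $V_m$ is the sum of the modes with $j<m$. The function $w$ has period $1/q$, so
\[
 H_{x,\alpha_0,\lambda V}=H_{x,\alpha_0,\lambda V_m}+\lambda w(x).
\]
Let $E_i(x,k)$, $1\leqslant i\leqslant q$, be the eigenvalues of the Floquet matrix
\[
 [H(x,k)u]_n=e^{ik}u_{n+1}+e^{-ik}u_{n-1}+\lambda V_m(x+n\alpha_0)u_n,\qquad n\in\Z/q\Z .
\]
The bands of $H_{x,\alpha_0,\lambda V_m}$ are $B_i(x)=\{E_i(x,k):0\leqslant k\leqslant\pi/q\}$. Since $H(x,k)$ is $2$-Lipschitz in $k$, each band has length at most $2\pi/q$. Two bands can meet only at a double eigenvalue of $H(x,0)$ or $H(x,\pi/q)$.

We claim that bands meet for only finitely many $x$. For $k\in\{0,\pi/q\}$, the discriminant of the characteristic polynomial of $H(x,k)$ is a Laurent polynomial in $z=e(x)$. The difference of two distinct diagonal entries is a Laurent polynomial whose coefficient of $z$ equals
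\[
 \tfrac12\lambda c_0\big(e(n\alpha_0)-e(n'\alpha_0)\big)\neq0 .
\]
Each such difference therefore tends to infinity as $|z|\to\infty$. By Gershgorin's theorem, the eigenvalues are simple for large $|z|$. So the discriminant does not vanish identically, which proves the claim. It follows that the set
\[
 \mathcal E=\{E:E-\lambda w(x)\text{ lies in two bands }B_i(x)\text{ for some }x\}
\]
is finite.

Suppose that $L_{\alpha_0}(E)=0$ and $E\notin\mathcal E$. The exponent of the periodic operator is continuous in $x$, nonnegative, and zero exactly on the spectrum. Hence the closed sets $\{x:E-\lambda w(x)\in B_i(x)\}$ cover $\T$. They are disjoint, so one of them is all of $\T$. For that index $i$,
\[
 |\lambda V(x)-E+E_i(x,0)-\lambda V_m(x)|\leqslant2\pi/q\qquad\text{for all }x .
\]
Both $\lambda V_m$ and $E_i(\cdot,0)$ are Lipschitz with constant at most $C\lambda(ab)^m$. Comparing oscillations on an $(m+l)$-cell by Corollary~\ref{cor:level}, we get
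\[
 c\lambda a^{m+l}\leqslant C\lambda a^mb^{-l}+4\pi b^{-m}.
\]
Since $ab>1$, we can fix $l=l(V)$ with $Cb^{-l}\leqslant ca^l/2$. Then $c\lambda a^l(ab)^m\leqslant8\pi$, which is false for large $m$. So all zeros lie in $\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
The rationals covered by Lemma~\ref{lem:finite} are dense, so we may choose one, $\alpha_0$, in $J$. Let $U$ be a finite union of open intervals containing the zeros of $L_{\alpha_0}$, with $|U|<\varepsilon$ and $\nu_{\alpha_0}(U)<\varepsilon/2$. The function $L_{\alpha_0}$ is continuous and tends to infinity with $|E|$, so it has a positive lower bound outside $U$. For small $\delta$, take $\mathcal G$ to be the set of frequencies allowed in Proposition~\ref{prop:rational}. It has positive measure and the required properties. The last assertion follows from Theorem~\ref{thm:main}\,(3).
\end{proof}

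The choice $\alpha_0=0$ gives an explicit condition for complete localization, valid for every $V\in\cW_{a,b}$. Indeed,
\[
 L_0(E)=\int_\T\operatorname{arccosh}\max\{1,|E-\lambda V(x)|/2\}\,dx
\]
is positive for all $E$ exactly when $\lambda(\max V-\min V)>4$. Under this condition, Proposition~\ref{prop:rational} gives uniform positivity, and hence localization on the whole spectrum, for a set of frequencies of density one at $0$.

\begin{proof}[Proof of Corollary~\ref{cor:allfreq}]
Choose $a\in(b^{-1},e^{-\sigma})$. Then $W=W_{a,b}$ has finite norm $\|W\|_\sigma\geqslant\|W\|_\infty$. Fix $\lambda>0$ with $\lambda\|W\|_\sigma<\varepsilon/4$. For every $\alpha$, the mass $\nu_\alpha((-\varepsilon/2,\varepsilon/2))$ is at least the free density of states $\varepsilon'>0$ of $(-\varepsilon/4,\varepsilon/4)$. Apply Theorem~\ref{thm:small} with $\varepsilon'$. For each $\alpha\in\mathcal G$, there is $E$ in the spectrum with $|E|<\varepsilon/2$ and $L_\alpha(E)>0$. We have
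\[
 S_E=Ae^F,\qquad F=\begin{pmatrix}0&0\\\lambda W-E&0\end{pmatrix},\qquad \|F\|_\sigma<\varepsilon .
\]
Suppose that continuous conjugates of this cocycle converge uniformly to a constant. By upper semicontinuity of the Lyapunov exponent, the constant is hyperbolic. Uniform hyperbolicity is open and invariant under conjugacy, so $(\alpha,S_E)$ is uniformly hyperbolic. By Johnson's theorem \cite{Jo}, $E$ is then outside the spectrum, a contradiction.
\end{proof}

\section{Scope and a uniformity problem}

The inequality $ab>1$ is essential to the splitting step. It makes the variation of the potential on an $m$-cell comparable to the amplitude of the $m$th mode, up to a power of $N$. For differentiable lacunary series the lower modes dominate that variation, and we make no claim about them.

We also do not prove dynamical localization, and we do not determine the spectral type on $\{L=0\}$ at intermediate coupling. It remains open whether the set $U$ in Theorem~\ref{thm:small} can always be taken empty.

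Finally, the set $\cF$ is obtained by a probabilistic argument, and $\lambda_1(\alpha)$ depends on the digits of $\alpha$. Theorem~\ref{thm:small} shows that the threshold for the conducting phase cannot be uniform in the frequency. We see no similar obstruction for the insulating phase.

\begin{problem}[All-frequency positivity]
Is there $C=C(a,b)$ such that, for $V=W_{a,b}$, the bound $L(\alpha,\lambda,E)\geqslant\log\lambda-C$ holds for every $\alpha$, every $\lambda>0$, and every $E$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BDJ} K.~Bjerkl\"ov, D.~Damanik, and R.~Johnson, \emph{Lyapunov exponents of continuous Schr\"odinger cocycles over irrational rotations}, Ann. Mat. Pura Appl. 187 (2008).

\bibitem{BE} P.~Borwein and T.~Erd\'elyi, \emph{Polynomials and Polynomial Inequalities}, Springer, 1995.

\bibitem{Bo} J.~Bourgain, \emph{On the spectrum of lattice Schr\"odinger operators with deterministic potential II}, J. Anal. Math. 88 (2002).

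\bibitem{BG} J.~Bourgain and M.~Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. 152 (2000).

\bibitem{BJ} J.~Bourgain and S.~Jitomirskaya, \emph{Absolutely continuous spectrum for 1D quasiperiodic operators}, Invent. Math. 148 (2002).

\bibitem{CGS} J.~Chan, M.~Goldstein, and W.~Schlag, \emph{On non-perturbative Anderson localization for $C^\alpha$ potentials generated by shifts and skew-shifts}, arXiv:math/0607302.

\bibitem{Ch} V.~Chulaevsky, \emph{Uniform Anderson localization, unimodal eigenstates and simple spectra in a class of ``haarsh'' deterministic potentials}, arXiv:1307.7047.

\bibitem{CS} V.~Chulaevsky and S.~Sodin, \emph{Anderson localisation in stationary ensembles of quasiperiodic operators}, arXiv:1906.05752.

\bibitem{CrS} W.~Craig and B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. 90 (1983).

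\bibitem{DF} D.~Damanik and J.~Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators I, II}, Graduate Studies in Mathematics, Amer. Math. Soc.

\bibitem{DE} A.~Dietlein and A.~Elgart, \emph{Level spacing and Poisson statistics for continuum random Schr\"odinger operators}, arXiv:1712.03925.

\bibitem{EK} A.~Elgart and A.~Klein, \emph{An eigensystem approach to Anderson localization}, J. Funct. Anal. 271 (2016).

\bibitem{Fu} A.~Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).

\bibitem{GJ} L.~Ge and S.~Jitomirskaya, \emph{Supercritical Anderson localization for Diophantine frequencies}, arXiv:2612.25132.

\bibitem{GS} M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).

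\bibitem{He} M.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983).

\bibitem{Im} J.~Z.~Imbrie, \emph{Localization and eigenvalue statistics for the lattice Schr\"odinger operator with discrete disorder}, Rev. Math. Phys. 33 (2021).

\bibitem{JK} S.~Jitomirskaya and I.~Kachkovskiy, \emph{All couplings localization for quasiperiodic operators with monotone potentials}, J. Eur. Math. Soc. 21 (2019).

\bibitem{JLS} S.~Jitomirskaya, N.~Levi, and T.~Stoiber, \emph{(Sharp arithmetic) localization beyond transversality}, arXiv:2610.17139.

\bibitem{Jo} R.~Johnson, \emph{Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients}, J. Differential Equations 61 (1986).

\bibitem{Kl} S.~Klein, \emph{Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function}, J. Funct. Anal. 218 (2005).

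\bibitem{Kr} H.~Kr\"uger, \emph{Multiscale analysis for ergodic Schr\"odinger operators and positivity of Lyapunov exponents}, arXiv:0905.1791.

\bibitem{Ma} J.~Matou\v{s}ek, \emph{Lectures on Discrete Geometry}, Springer, 2002.

\bibitem{SS} M.~Shamis and T.~Spencer, \emph{Bounds on the Lyapunov exponent via crude estimates on the density of states}, arXiv:1407.6433.

\bibitem{SoS} E.~Sorets and T.~Spencer, \emph{Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials}, Comm. Math. Phys. 142 (1991).

\bibitem{WY} X.~Wang and J.~You, \emph{Admissible Fourier lengths, KAM reducibility, and spectral applications}, arXiv:2609.11025.

\bibitem{WZ} Y.~Wang and Z.~Zhang, \emph{Uniform positivity and continuity of Lyapunov exponents for a class of $C^2$ quasiperiodic Schr\"odinger cocycles}, J. Funct. Anal. 268 (2015).

\bibitem{XZ} J.~Xu and S.~Zhang, \emph{Energy discontinuity of the Lyapunov exponent for quasiperiodic Schr\"odinger operators with Gevrey potentials}, arXiv:2610.32623.

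\end{thebibliography}
\end{document}
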